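# The passive polymer problem beyond perturbation theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a polymer or membrane advected by a Gaussian flow which is white in time, and whose correlations scale with the distance $z$ as $|z|^{\varepsilon}$. This problem has so far been treated by an expansion about the marginal value of $\varepsilon$. We prove that for $-2<\varepsilon<0$ all moments of the internal distances scale with the single exponent $\zeta=2/(2-\varepsilon)$, with matching upper and lower bounds. This holds for every inner dimension $D$ and every strength of the flow, provided the space dimension $d$ satisfies $|\varepsilon|\le d-2-\sigma$, where $\sigma=1$ for an incompressible flow. It covers the whole swollen regime of a polymer in $d\ge5$, part of it in $d=4$, and part of it for compressible flows in $d=3$. The lower bound on the overall size holds in every $d\ge3$. We also determine the size of the polymer in the overstretched regime and, in high dimension, in the regime where the flow is irrelevant.

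## 1 Introduction and Outline

Kraichnan's white-in-time flow [1] is the standard model in which scaling in turbulent transport can be tested. For point particles, dimensional analysis fails: higher moments of a passive scalar have anomalous exponents [2]. Wiese [3] replaced the particle by an elastic object of inner dimension $D$. Using the renormalization group, he identified three regimes. The flow is irrelevant for $\varepsilon<-2D/(2-D)$, it overstretches the object for $\varepsilon>0$, and it produces non-trivial scaling in between.

The exponent expected in the middle regime follows from power counting if neither the elasticity nor the flow amplitude is renormalized. A piece of length $\ell$ relaxes in a time $\ell^2$, so its size $R$ should obey $R^2\sim\ell^2R^{\varepsilon}$. This gives $\zeta=2/(2-\varepsilon)$. We claim no credit for this value. The question is whether it is true away from the marginal point, which for $D=2$ lies at $\varepsilon=-\infty$. Monomers which are close in space feel the same velocity, so rare folded configurations receive much stronger kicks than typical ones. They could change $\zeta$, or give each moment its own exponent.

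We show that neither happens, in the range stated in the abstract. Related work concerns manifolds in static flows [4], a solvable chain in layered flows [5], dumbbells in smooth flows [6], and simulations of long chains [7]. We know of no earlier non-perturbative determination of $\zeta$ for the model of [3].

The upper bound is the main difficulty. It is obtained in section 3 in three steps. First, we show that the flow cannot deform the object appreciably in a short time. Second, we show that once the object is deformed, elastic smoothing confines its self-contacts to a thin set, which carries little noise. Third, we combine these facts into a closed inequality for the noise strength. The lower bound is derived in section 4, and the other two regimes in section 5.

Two of our tools are borrowed. The trace condition behind Lemma 1 is of the type used by Peres, Popov and Sousi [8] to prove transience. The third step is the good-$\lambda$ method of Burkholder and Gundy [9].

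## 2 The passive polymer

### 2.1 Model

We set $a:=-\varepsilon$. The configuration is $r(x,t)\in\mathbb R^d$, with $d\ge3$ and $x\in\mathbb R^D$, and has period $L$ in each direction. Self-intersections are allowed. It obeys the Itô equation

$$\mathrm dr(x,t)=\Delta r(x,t)\,\mathrm dt+v(r(x,t),\mathrm dt)+\xi(x,\mathrm dt).\tag{2.1}$$

The noises $v$ and $\xi$ are independent, centered, Gaussian and white in time. The spatial covariance of $v$ is

$$\mathrm D_v^{ij}(z)=g\int\mathrm d^dk\,\Big(\delta^{ij}-\sigma\frac{k^ik^j}{k^2}\Big)\,\hat c(k)\,e^{ikz},\qquad \hat c(k)=|k|^{a-d}(1+k^2)^{-d}.\tag{2.2}$$

Here $g>0$ is arbitrary, and the last factor is a UV-cutoff. We allow $0\le\sigma\le1$. The case $\sigma=1$ is the incompressible flow of [3], and $\sigma<1$ is a compressible flow as in [10].

The thermal noise $\xi$ has covariance $\delta^{ij}T(x-y)$. The function $T$ is the periodization of a fixed non-zero function which is smooth, compactly supported, non-negative and positive definite.

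For $0<a<d$, the trace $c(z):=\mathrm D_v^{ii}(z)$ is the convolution of a Riesz kernel with a Bessel kernel. Hence

$$c_1(1+|z|)^{-a}\le c(z)\le c_0(1+|z|)^{-a}\tag{2.3}$$

with $c_0,c_1>0$. For $-2<a\le0$, the divergence of (2.2) at $k=0$ only affects uniform translations, and we consider $r$ modulo translations.

The coefficients of (2.1) are Lipschitz in $L^2$. It therefore has a unique mild solution, and stationary states exist by the Krylov–Bogoliubov argument [11]. Throughout, $\langle\cdot\rangle$ is the average in *any* state in which the increments of $r$ are stationary in $t$, homogeneous in $x$, and have finite moments. Constants $C$ never depend on $L$ or on the state. We write $\asymp$ for two-sided bounds with such constants, and $[X]_q:=\langle|X|^q\rangle^{1/q}$.

### 2.2 Observables and results

Let $B=[-1,1]^D$, and define

$$S_q(\ell):=\frac1{|\ell B|}\int_{\ell B}\mathrm d^Dx\,\big\langle|r(x,t)-r(0,t)|^q\big\rangle,\qquad R:=1+\operatorname{diam}r(\cdot,t),$$

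$$\zeta:=\frac2{2+a},\qquad\gamma:=a\zeta=2-2\zeta .$$

**Theorem 1.** *Let $D\ge1$, $0<a<2$ and $a\le d-2-\sigma$. There is $\ell_0$ such that for every $q>0$*

$$S_q(\ell)\asymp\ell^{\,q\zeta},\qquad \ell_0\le\ell\le L.\tag{2.4}$$

*Moreover, $[r(x,t)-r(y,t)]_q\le C_q|x-y|^\zeta$ for all $x,y$.*

**Theorem 2.** *Let $d\ge3$ and let $L$ be large.*

1. *For all $D\ge1$ and $-2<a<d$, one has $\langle R^{-2-a}\rangle\le CL^{-2}$.*
2. *Let $D=1$. Then $\langle R^2\rangle\asymp L^{2\zeta}$ for $-2<a<0$, and $\langle R^2\rangle\le CL^2$ for $0<a<d$.*
3. *Let $D=1$, $2<a<d-2$ and $a\le d-2-\sigma$. Then $\langle|r(x,t)-r(0,t)|^2\rangle\asymp|x|$ for $\ell_0\le|x|\le L/2$.*

### 2.3 Basic properties of the noise

For a test function $f$, set $r_t(f):=\int f(x)\,r(x,t)\,\mathrm d^Dx$. Then

$$\mathrm dr_t(f)=r_t(\Delta f)\,\mathrm dt+\mathrm dM_t(f).$$

The martingale $M(f)$ has the covariance rate

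$$\Sigma^{ij}_t(f)=g\int\mathrm d^dk\,\Big(\delta^{ij}-\sigma\frac{k^ik^j}{k^2}\Big)\hat c(k)\,|\hat\nu(k)|^2+\delta^{ij}\!\iint f(x)f(y)T(x-y),\tag{2.5}$$

where $\hat\nu(k)=\int f(x)e^{ikr(x,t)}\mathrm d^Dx$. Its trace defines a seminorm,

$$\|f\|_t^2:=\operatorname{tr}\Sigma_t(f)=\iint f(x)f(y)\,G_t(x,y),\qquad G_t(x,y):=c\big(r(x,t)-r(y,t)\big)+d\,T(x-y).$$

We denote the associated scalar product by $(f,f')_t$. For a time interval $J$ we set $\|f\|_J^2:=\int_J\|f\|_t^2\,\mathrm dt$.

Two properties are important. First, for $a>0$ the kernel $G_t$ is bounded and positive, so that $|f|\le f'$ implies $\|f\|_t\le\|f'\|_t$. Second, (2.5) gives the matrix inequality

$$\Sigma_t(f)\le\frac{\operatorname{tr}\Sigma_t(f)}{d-\sigma}\,\mathbb 1.\tag{2.6}$$

Let $P_u=e^{u\Delta}$, with kernel $p_u$, and let $\mathcal F_t$ be the right-continuous filtration. The following estimate says that the flow does not create contacts which the elastic relaxation would not produce on its own.

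**Lemma 1.** *Let $0<a\le d-2-\sigma$. For a stopping time $s$ and $u>0$,*

$$\big\langle c\big(r(x,s+u)-r(y,s+u)\big)\,\big|\,\mathcal F_s\big\rangle\le c_0\,|P_ur_s(x)-P_ur_s(y)|^{-a}.\tag{2.7}$$

*Proof.* The process $N_w=P_{u-w}r_{s+w}(x)-P_{u-w}r_{s+w}(y)$, $0\le w\le u$, is a martingale. Its covariance rate $\Sigma$ obeys (2.6). For $b>0$ and $U(N)=(b+|N|^2)^{-a/2}$,

$$\tfrac12\Sigma^{ij}\partial_i\partial_jU=\frac a2\,(b+|N|^2)^{-a/2-1}\Big[(a+2)\frac{N\cdot\Sigma N}{b+|N|^2}-\operatorname{tr}\Sigma\Big]\le0.\tag{2.8}$$

Thus $U(N_w)$ is a bounded supermartingale. Letting $b\to0$ gives (2.7). ∎

## 3 The upper bound

In this section the hypotheses of Theorem 1 hold, so that $\frac12<\zeta<1$. We fix $\alpha\in(\frac12,\zeta)$ and any $q$ with $2q(\zeta-\alpha)>D+2$.

### 3.1 The noise strength

Write $f^\lambda_x:=\lambda^{-D}f((\cdot-x)/\lambda)$. Let $\mathcal T$ be the set of functions supported in $B$, with zero integral and $C^2$-norm at most 1. Define

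$$K:=\sup_{\psi\in\mathcal T,\ 0<\lambda\le L}\lambda^{-2\zeta}\Big[\,\|\psi_0^\lambda\|^2_{[0,\lambda^2]}\Big]_q .\tag{3.1}$$

Since $G_t$ is bounded, scale $\lambda$ contributes at most $C\lambda^\gamma$. So $K$ is finite, and the scales $\lambda\le1$ contribute at most $C$. We show in the appendix that

$$[r(x,t)-r(y,t)]_{2q}\le C\sqrt K\,|x-y|^\zeta .\tag{3.2}$$

It remains to bound $K$ uniformly in $L$.

Fix $\psi\in\mathcal T$ and a scale $\Lambda\in[1,L]$, and replace $r(x,t)$ by $\Lambda^{-\zeta}r(\Lambda x,\Lambda^2t)$. In these units $c$ becomes $\Lambda^\gamma c(\Lambda^\zeta z)\le c_0|z|^{-a}$. The thermal kernel has period at least 1, and its mass per period is $C\Lambda^{\gamma-D}\le C$. Equations (2.6) and (2.7) are unchanged. We have to estimate

$$X:=\|\psi\|^2_{[0,1]},$$

with constants independent of $\Lambda$ and $\psi$.

Choose a smooth $\chi\ge0$, supported in $B$, with $\sum_{n\in\mathbb Z^D}\chi(x-n)=1$. For dyadic $\lambda\le1$ let $\Gamma_\lambda=\lambda\mathbb Z^D\cap B$. The functions $\lambda^D\chi_x^\lambda$, $x\in\Gamma_\lambda$, form a partition of unity on $B$. Let $\mathcal G_\lambda$ consist of the following $O(\lambda^{-D})$ functions, all with zero integral:

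- (a) $\chi^\lambda_x-\chi^\lambda_y$, for $x,y\in\Gamma_\lambda$ with $|x-y|_\infty\le\lambda$;
- (b) $\chi^{\lambda/2}_y-\chi^\lambda_x$, for $x\in\Gamma_\lambda$ and $y\in\Gamma_{\lambda/2}$ with $|x-y|_\infty\le\lambda/2$;
- (c) $(\psi-m_x)\chi^\lambda_x$, for $x\in\Gamma_\lambda$, where $m_x=\int\psi\chi_x^\lambda$.

Let $Z$ be the smallest random number such that

$$|r(x,t)-r(y,t)|\le\sqrt Z\,(1+|x|)\,|x-y|^\alpha\qquad\text{for }|x-y|\le1,\ t\in[0,1],\tag{3.3}$$

$$\|f\|_J\le\sqrt Z\,\lambda^\alpha\qquad\text{for all dyadic }\lambda\le1,\ f\in\mathcal G_\lambda,\ J\subset[0,1],\ |J|\le\lambda^2.\tag{3.4}$$

The appendix also shows that

$$[Z]_q\le C_1K.\tag{3.5}$$

Our aim is to prove that $X$ is much smaller than $Z$ whenever $Z$ is large.

### 3.2 Short times

From now on $A\ge1$ is an amplitude and $s\in[0,1]$ is a stopping time. Let $\rho$ be the infimum of the times $t\ge s$ at which (3.3) fails with $\sqrt Z$ replaced by $A$, capped at 1. On the event $\{Z\le A^2\}$ we have $\rho=1$.

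We first note that a mode receives little noise while it is small. Let $f\in C^2$ have zero integral and support in $2B$. Then, for $\delta,u\le1$,

$$\Big\langle\int_s^{(s+u)\wedge\rho}\mathbf 1_{|r_t(f)|\le\delta A}\,\|f\|_t^2\,\mathrm dt\ \Big|\ \mathcal F_s\Big\rangle\le C\delta A^2\big(|f|_{L^1}+u\,|\Delta f|_{L^1}\big).\tag{3.6}$$

To see this, apply Itô's formula to $U(Y)=(\delta^2A^2+|Y|^2)^{1/2}$ with $Y=r_t(f)$. This function is convex and has $|\nabla U|\le1$. Its Hessian is at least $(3\delta A)^{-1}\mathbb 1$ for $|Y|\le\delta A$. Up to time $\rho$ one has $|r_t(f)|\le CA|f|_{L^1}$ and $|r_t(\Delta f)|\le CA|\Delta f|_{L^1}$. This proves (3.6).

**Lemma 2.** *Given $\eta,\kappa>0$, there are $\tau>0$ and $A_0$ such that, for $A\ge A_0$ and $J=[s,s+\tau]\cap[0,1]$,*

$$\mathbb P\big(\|\psi\|_J^2>\eta A^2,\ Z\le A^2\,\big|\,\mathcal F_s\big)\le\kappa .$$

*Proof.* We use dyadic scales $\lambda\le h\le1$ and a threshold $\delta$, and set $\tau=\lambda^2$. We work on $\{Z\le A^2\}$. For $x\in\Gamma_h$ let $F_x:=\chi_x^\lambda$.

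Summing (3.4) over the scales between $\lambda$ and $h$ gives $\|F_x-\chi_x^h\|_J\le CAh^\alpha$. Next,

$$\psi=\sum_{x\in\Gamma_h}h^Dm_x\chi_x^h+\sum_{x\in\Gamma_h}h^D(\psi-m_x)\chi_x^h,\qquad\sum_xm_x=0,\quad|m_x|\le1.$$

Therefore

$$\|\psi\|_J^2\le CA^2h^{2\alpha}+C\sum_{x\in\Gamma_h}h^D\,\|F_x-F_0\|_J^2.\tag{3.7}$$

Join $x$ to $0$ by a path of at most $D/h$ nearest-neighbor links in $\Gamma_h$. For a link $l=(y,y')$ set $f_l=F_y-F_{y'}$, so that $\|f_l\|_J\le CAh^\alpha$. Call the link *open* at time $t$ if $|r_t(f_l)|>\delta A$, and *closed* otherwise.

Suppose that $\lambda^\alpha\le\delta/C$. By (3.3), the images of the supports of $F_y$ and $F_{y'}$ are then at least $\delta A/2$ apart when $l$ is open. In that case

$$(F_y,F_{y'})_t\le b:=c_0(\delta/2)^{-a}+C\lambda^{-D},\qquad\text{so}\qquad\|F_y\|_t^2+\|F_{y'}\|_t^2\le\|f_l\|_t^2+2b.$$

Follow the path from each end until the first open link is met, if there is one. This gives

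$$\|F_x-F_0\|_t\le\sum_{l\text{ closed}}\|f_l\|_t+2\Big(\sum_l\|f_l\|_t^2+2b\Big)^{1/2}.$$

Squaring and integrating over $J$, we find

$$\|F_x-F_0\|_J^2\le\frac Ch\sum_l\int_J\mathbf 1_{l\text{ closed}}\,\|f_l\|_t^2\,\mathrm dt+CA^2h^{2\alpha-1}+Cb.\tag{3.8}$$

We have $|f_l|_{L^1}+\tau|\Delta f_l|_{L^1}\le C$. By (3.6), the first term of (3.8), stopped at $\rho$, has conditional mean at most $C\delta A^2/h^2$.

Now insert (3.8) into (3.7) and choose the constants in order. Since $\alpha>\frac12$, we can take $h$ with $Ch^{2\alpha-1}\le\eta/3$. Then take $\delta$ with $C\delta/h^2\le\kappa\eta/3$, then $\lambda$ as required above, and finally $A_0$ with $Cb\le\eta A_0^2/3$. Markov's inequality completes the proof. ∎

### 3.3 Long times

We now show that a deformed object receives little noise once the heat flow has had time to act.

**Lemma 3.** *Given $\delta,\tau,\eta,\kappa\in(0,1)$, there is $A_0$ such that, for $A\ge A_0$, on the event $|r_s(\psi)|\ge\delta A$,*

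$$\mathbb P\big(\|\psi\|^2_{[s+\tau,1]}>\eta A^2,\ Z\le A^2\,\big|\,\mathcal F_s\big)\le\kappa .$$

*Proof.* Let $H=(r_s-r_s(0))/A$. We may assume that $H$ belongs to the set $\mathcal K$ of functions which vanish at $0$, satisfy (3.3) with $Z=1$, and have oscillation at least $2^{-D}\delta$ on $B$. This set is compact for locally uniform convergence. Its elements grow at most quadratically, uniformly. Hence $H\mapsto P_uH(x)$ is continuous from $\mathcal K$ to $C(B\times[\tau,1])$.

*The contact set.* Fix $H\in\mathcal K$. The function $P_uH(x)$ is real-analytic in $(x,u)$. For each $u$ it is non-constant on $B$, because $P_u$ is injective on tempered functions. Consider

$$V:=\{(x,y,u)\in B\times B\times[\tau,1]:\ P_uH(x)=P_uH(y)\}.$$

This set is compact and semianalytic, of dimension at most $2D$. Each of its slices at fixed $u$ has measure zero.

By the uniformization theorem [12, Theorem 0.1], a compact subanalytic set is the analytic image of a compact analytic manifold of the same dimension. Consequently $V$ is covered by $C_H\mu^{-2D}$ cubes of side $\mu$, for every $\mu\le1$.

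Take a small dyadic $\lambda$. Call $(x,y)\in\Gamma_\lambda^2$ *bad* at lag $u$ if $(x,y,u)$ lies within sup-distance $2\lambda$ of $V$, and *good* otherwise. Set

$$\beta_\lambda:=\sup_u\ \lambda^{2D}\,\#\{\text{bad pairs at lag }u\}.$$

Then $\beta_\lambda\to0$ as $\lambda\to0$. Indeed, if $\lambda_n\to0$ and $u_n\to u$, the bad pairs eventually lie in any given neighborhood of the slice of $V$ at $u$, which is a compact null set.

*Decomposition of the noise.* Let $t=s+u$ and $e_t:=\iint_{B\times B}G_t$. By positivity, $\|\psi\|_t^2\le e_t$ and $\|\chi\|_t^2\le e_t$. Insert the partition of unity in both variables, and call $e_t^{\rm good}$ the contribution of the good pairs. The bad set is symmetric, so the Cauchy–Schwarz inequality gives

$$e_t\le e_t^{\rm good}+\lambda^{2D}\sum_{\rm bad}\|\chi_x^\lambda\|_t^2\le e_t^{\rm good}+2\beta_\lambda e_t+2\lambda^{2D}\sum_{\rm bad}\|\chi_x^\lambda-\chi\|_t^2 .$$

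For $\beta_\lambda\le\frac14$ this becomes

$$e_t\le2e_t^{\rm good}+4\lambda^{2D}\sum_{\rm bad}\|\chi_x^\lambda-\chi\|_t^2.\tag{3.9}$$

*Bad pairs.* Passing successively to a nearest point of the next coarser grid, we write

$$\chi_x^\lambda-\chi=\sum_{\mu}f_{x,\mu},$$

where $\mu$ runs over the dyadic scales with $\lambda<\mu\le1$. Here $f_{x,\mu}$ is an element of $\mathcal G_\mu$ located within $O(\mu)$ of $x$, or a sum of two such elements if $\mu=1$. Define

$$I_\mu:=\int_\tau^{1-s}\mathrm du\ \lambda^{2D}\sum_{\rm bad}\|f_{x,\mu}\|^2_{s+u}.$$

On $\{Z\le A^2\}$ we bound $I_\mu$ in two ways. Replacing $\|f_{x,\mu}\|^2$ by the sum over all of $\mathcal G_\mu$ and using (3.4) gives

$$I_\mu\le C\beta_\lambda\,\mu^{2\alpha-2-D}A^2.\tag{3.10}$$

Alternatively, tile the $(x,y,u)$-space with cubes of side $\mu$. At most $C_H\mu^{-2D}$ of them contain bad points. In each of these, the pairs have total weight at most $C\mu^{2D}$, and only $O(1)$ elements of $\mathcal G_\mu$ occur. The time side of the cube consists of $1/\mu$ intervals of length $\mu^2$. Thus

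$$I_\mu\le C_H\,\mu^{2\alpha-1}A^2.\tag{3.11}$$

By Minkowski's inequality, the time integral of the last term of (3.9) is at most $4(\sum_\mu I_\mu^{1/2})^2$. The bound (3.11) makes this series summable, since $\alpha>\frac12$. By (3.10), the bound on each term tends to zero with $\lambda$. We can therefore fix $\lambda=\lambda(H,\eta)$ such that the time integral is at most $\eta A^2/2$.

*Good pairs.* The points $(x',y',u)$ contributing to $e^{\rm good}$ are at distance at least $\lambda$ from $V$. By compactness, $|P_uH(x')-P_uH(y')|\ge2\delta'$ there, for some $\delta'>0$. With the same $\lambda$ and the same bad pairs, the lower bound $\delta'$ holds for all $H'$ in a neighborhood of $H$. For such initial data, Lemma 1 gives

$$\Big\langle\int_{s+\tau}^1e_t^{\rm good}\,\mathrm dt\ \Big|\ \mathcal F_s\Big\rangle\le C(\delta'A)^{-a}+C,\tag{3.12}$$

where the last term is thermal.

Finitely many of these neighborhoods cover $\mathcal K$. The right-hand side of (3.12) is therefore bounded uniformly in $H\in\mathcal K$ and $A\ge1$. For $A$ large it is less than $\kappa\eta A^2/4$. The lemma follows from (3.9) and Markov's inequality. ∎

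### 3.4 A closed inequality for $K$

Given $s$, let $s'$ be the first time after $s$ at which $|r_t(\psi)|\ge\delta A$, capped at 1. Split $[s,1]$ at $s'$ and at $s'+\tau$. The first part is controlled by (3.6) if $\delta$ is small enough. The second is controlled by Lemma 2, which fixes $\tau$, and the third by Lemma 3. Hence, for any $\eta,\kappa>0$, there is $A_0$ such that

$$\mathbb P\big(\|\psi\|^2_{[s,1]}>\eta A^2,\ Z\le A^2\,\big|\,\mathcal F_s\big)\le\kappa\qquad\text{for }A\ge A_0.\tag{3.13}$$

Choose for $s$ the first time at which $\|\psi\|^2_{[0,s]}=\eta A^2$, capped at 1. Then (3.13) yields

$$\mathbb P(X>2\eta A^2)\le\kappa\,\mathbb P(X\ge\eta A^2)+\mathbb P(Z>A^2)\qquad\text{for }A\ge A_0.$$

Integrating against $\mathrm d(A^{2q})$, we obtain

$$\big\langle(X/2\eta)^q\big\rangle\le A_0^{2q}+2^q\kappa\,\big\langle(X/2\eta)^q\big\rangle+\langle Z^q\rangle .$$

All terms are finite. With $\kappa=2^{-q-1}$ and (3.5), it follows that

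$$[X]_q\le4\eta\,(A_0^2+C_1K).$$

We now take $\eta=1/(8C_1)$, and then the supremum over $\psi$ and $\Lambda$. The result is

$$K\le C+\tfrac12K.\tag{3.14}$$

To summarize: $K$ is bounded independently of $L$. Since $q$ can be taken arbitrarily large, (3.2) proves the upper bounds of Theorem 1.

## 4 The lower bound

### 4.1 Instability of a small object

We return to the original units and prove part 1 of Theorem 2. Let $k_0=2\pi/L$. Let $f$ be $L^{-D}\cos(k_0x_1)$ on one period and zero elsewhere. The mode $Y=r_t(f)$ obeys

$$\mathrm dY=-k_0^2\,Y\,\mathrm dt+\mathrm dM(f).$$

Write $n=Y/|Y|$ and $\Sigma=\Sigma_t(f)$. Stationarity of $\ln(b+|Y|^2)$, for $b>0$, gives

$$\Big\langle\frac{|Y|^2(\operatorname{tr}\Sigma-2\,n\cdot\Sigma n)+b\operatorname{tr}\Sigma}{(b+|Y|^2)^2}\Big\rangle\le2k_0^2.\tag{4.1}$$

Since $d-2-\sigma\ge0$, equation (2.5) implies

$$\operatorname{tr}\Sigma-2\,n\cdot\Sigma n\ \ge\ gI,\qquad I:=\int\mathrm d^dk\ \hat c(k)\,\frac{(k\cdot n)^2}{k^2}\,|\hat\nu(k)|^2 .$$

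For large $L$, the thermal part of $\operatorname{tr}\Sigma$ is a positive constant. Letting $b\to0$ in (4.1) then shows that $Y\neq0$ almost surely, and that

$$\langle I/|Y|^2\rangle\le2k_0^2/g.\tag{4.2}$$

To bound $I$ from below, take a smooth, compactly supported $\omega$ equal to 1 near the unit ball. With $z_0=r(0,t)$, set

$$\varphi(z)=\tfrac12\big(n\cdot(z-z_0)\big)^2\,\omega\big((z-z_0)/R\big).$$

On the range of $r$ we have $n\cdot\nabla\varphi=n\cdot(z-z_0)$. Since $\int f=0$, this gives $|Y|=\int f(x)\,(n\cdot\nabla\varphi)(r(x,t))\,\mathrm d^Dx$. By the Cauchy–Schwarz inequality in Fourier space, and by scaling with $R\ge1$,

$$|Y|^2\le CI\int\mathrm d^dk\ \frac{k^2|\hat\varphi(k)|^2}{\hat c(k)}\le CIR^{2+a}.$$

Together with (4.2), this is the claim $\langle R^{-2-a}\rangle\le CL^{-2}$. In particular, $R\ge L^\zeta/C$ with probability at least $\frac12$.

### 4.2 Intermediate scales

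We now assume the hypotheses of Theorem 1, so that $K\le C$. Let $\bar\chi$ be the uniform probability density on one period.

By (A.1) and stationarity, $\langle\|\chi_x^\lambda-\chi_x^{2\lambda}\|_t^2\rangle\le C\lambda^{-\gamma}$. Sum the corresponding norms over doubling scales up to a scale $\lambda'\in(L/2,L]$. After periodization, $\chi_x^{\lambda'}-\bar\chi$ is the average over $y$ of $\chi^{\lambda'}_x-\chi_y^{\lambda'}$, to which (A.1) applies as well. This gives

$$\langle\|\chi_x^\lambda-\bar\chi\|_t^2\rangle\le C\lambda^{-\gamma}\qquad\text{for }\lambda\le L.\tag{4.3}$$

We first show that the center of mass often receives little noise. Combine section 4.1 with (3.3) and (3.5) at $\Lambda=L$. For a small constant $h$, with probability at least $\frac38$, there are two grid points $x,y\in L\Gamma_h$ for which the supports of $\chi_x^{hL}$ and $\chi_y^{hL}$ have images at least $L^\zeta/C$ apart. On this event $(\chi_x^{hL},\chi_y^{hL})_t\le CL^{-\gamma}$, and so

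$$\|\chi_x^{hL}\|_t^2\le\|\chi_x^{hL}-\chi_y^{hL}\|_t^2+CL^{-\gamma}.$$

Apply (4.3) and Markov's inequality at the finitely many grid points. We obtain

$$\mathbb P\big(\|\bar\chi\|_t^2\le CL^{-\gamma}\big)\ge\tfrac14.\tag{4.4}$$

Now let $Q\le\ell\le L$ and $\lambda=\ell/Q$, where $Q$ is a large constant. By (3.3) at $\Lambda=\lambda$, with probability at least $\frac{15}{16}$, the image of the support of $\chi_0^\lambda$ has diameter at most $C\lambda^\zeta$. Then (2.3) gives $\|\chi_0^\lambda\|_t^2\ge\lambda^{-\gamma}/C$. Using (4.3) and (4.4) as well, with probability at least $\frac18$ we have both

$$\|\chi_0^\lambda\|_t^2\ge Q^\gamma\ell^{-\gamma}/C\qquad\text{and}\qquad\|\chi_0^\ell\|_t^2\le C\ell^{-\gamma}.$$

These constants do not depend on $Q$. For $Q$ large, the function $f=\chi_0^\lambda-\chi_0^\ell$ therefore satisfies $\langle\|f\|_t^2\rangle\ge\ell^{-\gamma}/C$. On the other hand, stationarity of $|r_t(f)|^2$ gives

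$$\langle\|f\|_t^2\rangle=-2\langle r_t(f)\cdot r_t(\Delta f)\rangle\le C\ell^{-2}S_2(\ell).$$

Hence $S_2(\ell)\ge\ell^{2\zeta}/C$. The lower bound for $q>2$ follows by Jensen's inequality. For $q<2$ it follows by Hölder's inequality and the upper bound on $S_4$. This completes the proof of Theorem 1.

## 5 The other two regimes

Here $D=1$. Let $\mathcal B(x):=\langle|r(x,t)-r(0,t)|^2\rangle$. Stationarity of the non-zero Fourier modes of $r$ gives the exact relation

$$\mathcal B''(x)=\langle G_t(x,0)\rangle-\frac1L\int_0^L\langle G_t(y,0)\rangle\,\mathrm dy,\qquad\mathcal B(0)=\mathcal B'(0)=0.\tag{5.1}$$

Only differences of $G_t$ occur, so (5.1) also makes sense for $a<0$.

### 5.1 Overstretching

We have $\mathcal B''(0)=2\langle|\partial_xr|^2\rangle$ and $(\operatorname{diam}r)^2\le L\int_0^L|\partial_xr|^2$. For $a>0$ the kernel $G_t$ is bounded, so $\langle R^2\rangle\le CL^2$.

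For $\varepsilon=-a\in(0,2)$ one has $c(0)-c(z)\le C|z|^\varepsilon$. Equation (5.1) then gives

$$\langle R^2\rangle\le CL^2\langle R^\varepsilon\rangle\le CL^2\langle R^2\rangle^{\varepsilon/2}.$$

Thus $\langle R^2\rangle\le CL^{4/(2-\varepsilon)}$. The matching lower bound is section 4.1. This proves part 2 of Theorem 2, including Kolmogorov scaling in an incompressible flow in $d=3$.

### 5.2 Irrelevance of the flow

Assume the hypotheses of part 3. Consider the martingale $N_w=P_{t-w}r_w(x)-P_{t-w}r_w(0)$, for $w\le t$. Let $V_w$ be the thermal variance per component which it accumulates during $[w,t]$. This quantity is deterministic, and $V_{-\infty}\asymp|x|$ for $\ell_0\le|x|\le L/2$. In particular $\mathcal B(x)\ge|x|/C$.

Set

$$U_w=\big(1+|N_w|^2+(d-2-a)V_w\big)^{-a/2}.$$

By (2.8), the flow contributes a non-positive drift to $U_w$. The thermal noise contributes at most $-\frac a2(d-2-a)\,|\dot V_w|\,U_w^{1+2/a}$, which cancels the explicit time derivative. Hence $U_w$ is a supermartingale, and

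$$\langle G_t(x,0)\rangle\le C(1+|x|)^{-a/2}\qquad\text{for }|x|\le L/2.$$

This is integrable for $a>2$. Equation (5.1) then gives $\mathcal B(x)\le C|x|$, which proves part 3.

## 6 Conclusions

For $-2<\varepsilon<0$ and $|\varepsilon|\le d-2-\sigma$, the exponent $\zeta=2/(2-\varepsilon)$ is exact at any coupling and for any $D$, and the internal distances show no multiscaling. For a polymer in an incompressible flow in $d\ge5$, this is the entire window identified in [3].

Our result does not cover everything.

- For an incompressible flow in $d=3$ and $-2<\varepsilon<0$, we have only $L^{2\zeta}/C\le\langle R^2\rangle\le CL^2$ for the polymer. The restriction on $d$ enters the upper bound solely through Lemma 1, so a proof of (2.7), with any constant, would close this gap.
- We have no sharp result for membranes with $\varepsilon\le-2$, nor at the marginal values $\varepsilon=-2$ and $\varepsilon=0$.
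- We do not treat self-avoidance, nor the anomalous scaling of the monomer density, which is a different observable from $S_q$.

## A Some estimates

We prove (3.2) and (3.5), using only the definition (3.1) of $K$.

**General test functions.** Suppose that $f$ has zero integral, and that $f$ and its first two derivatives are bounded by $C(1+|x|)^{-D-2}$. Then, for $\lambda\le L$ and a deterministic interval $J$ with $|J|\le\lambda^2$,

$$\big[\,\|f_x^\lambda\|_J\big]_{2q}\le C\sqrt K\,\lambda^\zeta.\tag{A.1}$$

Indeed, let $\omega_n(x)=\chi(4x-n)$ and $m_n=\int f\omega_n/\int\omega_n$. Since $\sum_n m_n=0$,

$$f=\sum_n(f-m_n)\,\omega_n+\sum_nm_n(\omega_n-\omega_0).$$

Write each $\omega_n-\omega_0$ as a sum of $O(|n|)$ nearest-neighbor differences. This expresses $f$ through translates of elements of $\mathcal T$, with summable coefficients. Minkowski's inequality and homogeneity give (A.1).

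**Smoothed gradients.** For $w\le L^2$, let

$$\Xi_w(x,t):=\nabla P_wr(x,t)=\int_{-\infty}^t\mathrm dM_{t'}\big(\nabla p_{w+t-t'}(x-\cdot)\big).$$

Split this integral into the ranges $u:=w+t-t'\in[w',2w']$, with $w'=2^jw$.

If $w'\le L^2$, write $\nabla p_u=p_{u-w'/2}*\nabla p_{w'/2}$, and use $p_{u-w'/2}\le Cp_{2w'}$. By the Burkholder–Davis–Gundy inequality and (A.1), this range contributes at most $C\sqrt K\,w'^{(\zeta-1)/2}$ to $[\Xi_w]_{2q}$.

If $w'>L^2$, write $\nabla p_u=p_{u-L^2/2}*\nabla p_{L^2/2}$. The periodization of the first factor may be replaced by its deviation from its mean, which is at most $CL^{-D}e^{-w'/(CL^2)}$. These ranges contribute $C\sqrt K\,L^{\zeta-1}$ in total.

Since $\zeta<1$, we conclude that

$$[\Xi_w(x,t)]_{2q}\le C\sqrt K\,w^{(\zeta-1)/2}.\tag{A.2}$$

The same bound holds for the supremum of $|\Xi_w(x,t)|$ over a time interval of length $w$. To see this, use $\mathrm d\Xi_w=\Delta P_{w/2}\Xi_{w/2}\,\mathrm dt+\mathrm dM(\nabla p_w(x-\cdot))$. Bound the drift by (A.2) and the martingale by (A.1).

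Finally, $\Xi_{w''}=p_{w''-w}*\Xi_w$, and $p_{w''-w}(x-\cdot)\le Cp_{8w}(x_0-\cdot)$ for $w''\in[2w,4w]$ and $|x-x_0|_\infty\le\sqrt w$. The bound (A.2) therefore also holds for the supremum of $|\Xi_{w''}|$ over these $w''$, these $x$, and a time interval of length $w$.

**Increments.** For $w=|x-y|^2$ we use

$$r=P_wr-\int_0^w\nabla\cdot P_{u/2}\,\Xi_{u/2}\,\mathrm du.\tag{A.3}$$

By (A.2), the increment of the first term between $x$ and $y$ has norm at most $C\sqrt K\,|x-y|^\zeta$. The second term has norm at most $C\sqrt K\int_0^wu^{\zeta/2-1}\mathrm du\le C\sqrt K\,|x-y|^\zeta$. With periodicity, this proves (3.2).

**The variable $Z$.** Work in the units of section 3.1. For each dyadic $\lambda\le1$, a unit space-time box contains $O(\lambda^{-D-2})$ boxes of spatial size $\lambda$ and duration $\lambda^2$. Bounding a supremum by the sum of $2q$-th powers, we find

$$\Big\langle\sup_{w\le1,\ x,\ t\in[0,1]}\Big(\frac{w^{(1-\alpha)/2}\,|\Xi_w(x,t)|}{1+|x|}\Big)^{2q}\Big\rangle\le CK^q\sum_{n\in\mathbb Z^D}(1+|n|)^{-2q}\sum_\lambda\lambda^{2q(\zeta-\alpha)-D-2}\le CK^q.$$

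Inserted into (A.3), this controls the constant in (3.3). The same sum over $\lambda$, together with (A.1), controls the constant in (3.4). This proves (3.5).
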